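\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[top=3.5cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

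\begin{document}

\title[Blow-up for the defocusing Grushin--Schr\"odinger equation]{Finite Time Blow-up for Defocusing Schr\"odinger Equations with a Baouendi--Grushin Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finite time blow-up for the defocusing Schr\"odinger equation associated to the Baouendi--Grushin operator on $\R^d\times\R$, for every odd power. This includes the cubic equation on the Grushin plane, which is energy-subcritical. The data are bounded, have finite energy, are smooth away from one point, and lie in an endpoint Besov space where the equation is locally well-posed. We then apply the construction to Sobolev data slightly above the classical threshold. A generic solution either blows up, or has an amplitude which exceeds a power of $t$ along a sequence of times. This power tends to infinity at the threshold.
\end{abstract}

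\maketitle

\section{Introduction}

\subsection{The Baouendi--Grushin operator}
Let $d\ge1$. The operator of Baouendi and Grushin \cite{Ba,Gr} that we study is
\[
 -\Delta_G=-\Delta_x-|x|^2\partial_y^2,\qquad (x,y)\in\R^d\times\R .
\]
Its homogeneous dimension is $Q=d+2$, and $H^s_G$ denotes the domain of $(\operatorname{id}-\Delta_G)^{s/2}$. Given an odd integer $\kappa\ge3$, this article is about the defocusing equation
\begin{equation}\label{NLS}\tag{NLS-G}
 i\partial_tu+\Delta_Gu=F(u):=|u|^{\kappa-1}u .
\end{equation}
The mass and the energy $\frac12\|(-\Delta_G)^{1/2}u\|_{L^2}^2+\frac1{\kappa+1}\|u\|_{L^{\kappa+1}}^{\kappa+1}$ are conserved. Solutions are preserved by the scaling
\begin{equation}\label{scaling}
 u^\ell(t,x,y)=\ell^{2r}u(\ell^2t,\ell x,\ell^2y),\qquad r:=\frac1{\kappa-1},
\end{equation}
so the critical regularity is $\frac Q2-2r$. The main case is the cubic equation on the Grushin plane, $(d,\kappa)=(1,3)$. Its critical regularity is $\frac12$, well below that of the energy.

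The Sobolev embedding gives local well-posedness in $H^s_G$ for $s>\frac Q2$. Following Burq and Latocca \cite{BL}, we call this the \emph{classical} theory. They go below the Sobolev threshold when $y$ has dimension at least two, and they obtain global solutions for some fractional equations. Our setting is the one that their method leaves out, because the linear flow does not disperse \cite{BGX,GG10}. Whether the local solutions are global was asked by G\'erard and Grellier \cite{GG10}; see also \cite{GL}.

We observe that, for functions which are odd in $x$, the Sobolev embedding still holds in an endpoint Besov space. This space allows singularities which are homogeneous of degree zero. The strength of some of these singularities obeys an ordinary differential equation that blows up.

\subsection{Main results}
For $N\in2^{\mathbb N}=\{1,2,4,\dots\}$, let $P_N$ be the spectral projector of $-\Delta_G$ on $[N^2,4N^2)$ if $N\ge2$, and on $[0,4)$ if $N=1$. Set
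\[
 [u]_N=N^{Q/2}\|P_Nu\|_{L^2},\qquad \|u\|_{\B^\gamma}=\sup_N N^\gamma[u]_N .
\]
A function is called \emph{odd} if $u(-x,y)=-u(x,y)$. For $\gamma\ge0$, let $\B^\gamma$ be the space of odd $u\in L^2$ with $\|u\|_{\B^\gamma}<\infty$, and let $\B=\B^0$. Thus $\B$ is the odd part of the Besov space $B^{Q/2}_{2,\infty}$ of $-\Delta_G$. It contains the odd part of $H^{Q/2}_G$, and it is contained in $H^s_G$ for every $s<\frac Q2$. The classical theory extends to this space.

\begin{proposition}[Endpoint Cauchy theory]\label{prop.lwp}
We have $\B\hookrightarrow L^\infty$. Every $u_0\in\B$ gives rise to a maximal solution
\[
 u\in \mathcal C^0([0,T^*),H^1_G)\cap L^\infty_{\rm loc}([0,T^*),\B)
\]
of \eqref{NLS}, with $T^*\gtrsim\|u_0\|_{\B}^{1-\kappa}$. It is unique among bounded solutions in $\mathcal C^0L^2$, depends on $u_0$ in a locally Lipschitz way, and conserves mass and energy. If $T^*<\infty$, then $\|u(t)\|_\B\to\infty$ as $t\to T^*$. If $u_0\in H^s_G$ with $s\ge\frac Q2$, then $u\in\mathcal C^0([0,T^*),H^s_G)$.
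\end{proposition}

The main theorem says that these solutions need not be global.

\begin{maintheorem}[Finite time blow-up]\label{thm.A}
Let $d\ge1$, let $\kappa\ge3$ be odd, and let $T>0$ and $0<\gamma\le\frac14$. There exist $\delta>0$ and $u_0\in\B$, smooth away from the origin, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\|v_0\|_{\B^\gamma}\le\delta$, the solution with datum $u_0+v_0$ has $T^*=T$ and
\[
 (T-t)^{-r}\lesssim\|u(t)\|_{L^\infty}\lesssim 1+(T-t)^{-r}.
\]
More precisely, there are a bounded profile $\Phi$, a real phase $\vartheta(t)$ and a scale $\ell(t)=\ell_0(T-t)^\beta$ with $\beta>1$, all independent of $v_0$, such that
\begin{equation}\label{selfsim}
 u(t,x,y)=\frac{e^{i\vartheta(t)}}{(T-t)^r}\,\Phi\Big(\frac x{\ell(t)},\frac{y-Qt}{\ell(t)^2}\Big)+O_{L^\infty}(1).
\end{equation}
\item For every $\gamma'>0$ and every $v_0\in\B^{\gamma'}$, of any size, the solution with datum $u_0+v_0$ has $T^*\le T$.
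\item We have $\|u_0\|_\B\lesssim T^{-r}$. Given $s<\frac Q2$, one can choose $u_0$ arbitrarily small in $H^s_G$.
\end{enumerate}
\end{maintheorem}

By (iii), blow-up occurs for arbitrarily small data in $\B$. By (ii) and (iii), for each $T>0$ and $s<\frac Q2$, the data that blow up by time $T$ are dense in the odd part of $H^s_G$.

\begin{remark}[Explicit data]\label{rem.explicit}
Let $\mu>0$ be large enough. Let $\zeta\in\mathcal C_c^\infty$ be even in $x$ and equal to $1$ near the origin. For every complex $a\ne0$, the datum
\[
 a\,\zeta(x,y)\,x_1\Big(\frac{|x|^2}2-iy\Big)^{-\frac12-i\mu}
\]
belongs to $\B$, and its solution blows up no later than $C(\mu)|a|^{1-\kappa}$. This is checked after the proof of Theorem~\ref{thm.A}.
\end{remark}

\begin{remark}[On the nature of the singularity]
The linear flow is an isometry of $\B$, so linear solutions with these data remain uniformly bounded. The blow-up is therefore nonlinear, unlike the dispersive blow-up of \cite{BS}. The conservation laws do not prevent it because $\ell(t)$ is much smaller than the parabolic scale $\sqrt{T-t}$, so the singular core carries a vanishing amount of energy. The focusing equation is treated in the same way, with $\mu$ replaced by $-\mu$.
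\end{remark}

\begin{remark}[On the regularity of the data]
The datum $u_0$ is discontinuous at the origin, and it just fails to belong to $H^{Q/2}_G$. We do not prove that a smooth solution blows up in finite time, so the question of \cite{GG10} remains open for smooth data. Theorem~\ref{thm.A} answers it in the negative at the endpoint of the classical theory.
\end{remark}

The construction also applies to classical solutions. In part (ii) below no symmetry is assumed.

\begin{maintheorem}[Growth of classical solutions]\label{thm.B}
Let $d\ge1$ and let $\kappa\ge3$ be odd. There exists $c>0$ such that the following holds for $0<\gamma\le c$ and $s=\frac Q2+\gamma$.
\begin{enumerate}[label=(\roman*)]
\item There are times $t_n\to\infty$ and smooth solutions $u_n$ on $[0,t_n]$, with Schwartz data, such that
\[
 \|u_n(0)\|_{H^s_G}\to0,\qquad t_n^{-c/\gamma}\,\|u_n(t_n)\|_{L^\infty}\to\infty .
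\]
\item For all data in a dense $G_\delta$ subset of $H^s_G$, the solution either blows up in finite time, or is global and satisfies
\[
 \limsup_{t\to\infty}\ t^{-c/\gamma}\,\|u(t)\|_{L^\infty}=\infty .
\]
\end{enumerate}
\end{maintheorem}

Since $H^s_G\hookrightarrow L^\infty$, the same lower bounds hold for the $H^s_G$ norm. In particular, no fixed power of $t$ bounds the classical solutions for all $s>\frac Q2$.

\subsection{Some related results}
G\'erard and Grellier \cite{GG10} wrote \eqref{NLS} as a system of transport equations, one for each Hermite level. They introduced the cubic Szeg\H o equation as a model for the interaction of a level with itself. Smooth solutions of that model are global and uniformly bounded \cite{GG10}, although their Sobolev norms are generically unbounded \cite{GG17}. We use the same decomposition but keep the true interaction, and Theorem~\ref{thm.B} shows that the bound on the amplitude is lost. A one-level equation also appears in Gassot's work on traveling waves on the Heisenberg group \cite{Ga}. Below the classical threshold, Gassot and Latocca \cite{GL} constructed local solutions for random data.

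For the Euclidean defocusing equation, smooth blow-up was obtained in \cite{MRRS} and, in lower dimensions, in \cite{BCGS}. Rough self-similar blow-up for defocusing wave equations is discussed in \cite[Appendix A]{CIP}. All these results concern energy-supercritical powers. We know of no earlier blow-up result for the defocusing cubic equation on the Grushin plane.

Our strategy comes from the work of Elgindi and Jeong on incompressible fluids \cite{EJ1,EJ2}. They use a symmetry to obtain well-posedness in a class which contains scale-invariant solutions, and then cut off a scale-invariant solution that blows up. Our use of a small power of the scaling variable as a perturbation parameter is inspired by Elgindi \cite{El}. The passage from arbitrarily large growth to generic unbounded orbits is a Baire argument in the spirit of \cite{Ha,GG17}.

\subsection{Structure of the article and notation}
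Section~\ref{sec.prelim} contains the product estimates and the proof of Proposition~\ref{prop.lwp}. Theorem~\ref{thm.A} is proved in Section~\ref{sec.blowup}, and Theorem~\ref{thm.B} in Section~\ref{sec.classical}.

We write $\kappa=2p-1$, so that $F(u)=u^p\bar u^{p-1}$. For $1\le j\le\kappa$, we set $z^{(j)}=z$ if $j\le p$ and $z^{(j)}=\bar z$ if $j>p$. The letters $N,K,K',M$ denote elements of $2^{\mathbb N}$, and
\[
 S_N=\sum_{K\le N}P_K,\qquad \omega_{N,K}=\min\Big(\frac NK,\frac KN\Big),\qquad \{u\}_N=\sum_{K\le N}\frac KN[u]_K .
\]
The symbol $X^k$ stands for any product of $k$ vector fields among $\partial_{x_j}$ and $x_j\partial_y$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Implicit constants may depend on $d$, $\kappa$, orders of differentiation and the number $\mu$ fixed in Section~\ref{sec.blowup}. They never depend on $N$, $T$, or the parameters $\eps$ and $\Lambda$ introduced there.

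\section{Some useful results}\label{sec.prelim}

\subsection{The first Hermite level}
After a Fourier transform in $y$, the operator $-\Delta_G$ becomes $-\Delta_x+\eta^2|x|^2$, whose eigenvalues are $(2m+d)|\eta|$, $m\ge0$. The corresponding eigenspace is called \emph{level} $m$. Its elements have parity $(-1)^m$. Level $1$ is spanned by the functions $x_je^{-|\eta||x|^2/2}$ and has eigenvalue $Q|\eta|$. For $\psi\in L^\infty(0,\infty)$ we define
\[
 \U\psi(x,y)=x_1\int_0^\infty e^{i\eta y-\eta|x|^2/2}\,\psi(\eta)\frac{\dd\eta}{\sqrt\eta}.
\]
Direct computations give
\begin{equation}\label{U.basic}
 \|\U\psi\|_{L^\infty}\le\sqrt{2\pi}\,\|\psi\|_{L^\infty},\qquad \U\big(\psi(\ell^2\cdot)\big)(x,y)=\U\psi\Big(\frac x\ell,\frac y{\ell^2}\Big),
\end{equation}
\begin{equation}\label{U.point}
 \U\psi(x,0)=\sqrt2\,\frac{x_1}{|x|}\int_0^\infty e^{-\eta}\,\psi\Big(\frac{2\eta}{|x|^2}\Big)\frac{\dd\eta}{\sqrt\eta}.
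\end{equation}
Moreover $P_N\U\psi=\U(\mathbf 1_{I_N}\psi)$, where $I_N=\{N^2\le Q\eta<4N^2\}$ for $N\ge2$ and $I_1=\{Q\eta<4\}$. The function $X^k\U\psi$ has the form $\int e^{i\eta y}\eta^{k/2-1}q(\sqrt\eta\,x)e^{-\eta|x|^2/2}\psi(\eta)\dd\eta$ with $q$ a polynomial. By Plancherel's theorem,
\begin{equation}\label{U.weight}
 \|\langle Nx\rangle X^kP_N\U\psi\|_{L^2}\lesssim N^{k-Q/2}\sup_{I_N}|\psi|,
\end{equation}
provided that $N\ge2$ or that $\psi$ vanishes on $(0,1)$. In the latter case $\U\psi\in\B$.

\subsection{Embeddings and products}

\begin{lemma}[Bernstein estimates]\label{lem.bern}
For $u\in L^2$ and $k\ge0$,
\[
 \|X^kP_Nu\|_{L^2}\lesssim N^{k-Q/2}[u]_N,\qquad \|X^kP_Nu\|_{L^\infty}\lesssim N^k[u]_N .
\]
If $u$ is odd, then $|P_Nu(x,y)|\lesssim\min\big(N|x|,\langle Nx\rangle^{-1/2}\big)[u]_N$.
\end{lemma}

\begin{proof}
Each field $X^1$ satisfies $\|X^1w\|_{L^2}^2\le(-\Delta_Gw,w)$ and changes the level by at most one. It therefore maps functions with spectrum in $[0,R]$ to functions with spectrum in $[0,3R]$. This gives the $L^2$ bound.

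By Mehler's formula, the kernel of $e^{t\Delta_G}$ on the diagonal is
\[
 \frac1{2\pi}\int_\R\Big(\frac{|\eta|}{2\pi\sinh(2t|\eta|)}\Big)^{d/2}e^{-|\eta||x|^2\tanh(t|\eta|)}\dd\eta\lesssim t^{-Q/2}\big\langle x/\sqrt t\big\rangle^{-1}.
\]
Indeed, scaling reduces this to $t=1$, where the integrand is $O(e^{-c|\eta|}e^{-c|x|^2\min(\eta^2,|\eta|)})$. If $w$ has spectrum in $[0,CN^2]$, write $w=e^{t\Delta_G/2}(e^{-t\Delta_G/2}w)$ with $t=N^{-2}$. The Cauchy--Schwarz inequality gives $|w(x,y)|\lesssim N^{Q/2}\langle Nx\rangle^{-1/2}\|w\|_{L^2}$, and we apply this to $w=X^kP_Nu$. Finally, if $u$ is odd then $P_Nu(0,y)=0$, so $|P_Nu|\le|x|\,\|\nabla_xP_Nu\|_{L^\infty}$.
\end{proof}

\begin{corollary}\label{cor.embed}
If $u$ is odd and $k\ge0$, then
\begin{equation}\label{low}
 \|X^kS_Nu\|_{L^\infty}\lesssim N^k\max_{K\le N}[u]_K,\qquad |X^kS_Nu|\lesssim N^k\langle Nx\rangle\{u\}_N .
\end{equation}
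In particular $\B\hookrightarrow L^\infty$. For $\gamma>0$, the elements of $\B^\gamma$ are continuous and vanish on $\{x=0\}$.
\end{corollary}

\begin{proof}
Sum Lemma~\ref{lem.bern} over $K\le N$. For the first bound with $k=0$, use that $\sum_K\min(K|x|,\langle Kx\rangle^{-1/2})$ is bounded uniformly in $x$. If $u\in\B^\gamma$ with $\gamma>0$, the series $\sum P_Nu$ converges uniformly.
\end{proof}

\begin{lemma}[Products]\label{lem.prod}
\begin{enumerate}[label=(\roman*)]
\item For $n\ge1$ and $u_1,\dots,u_\kappa\in\B$,
\[
 [u_1\cdots u_\kappa]_N\lesssim_n\sum_K\min\Big(\frac NK,\frac{K^n}{N^n}\Big)\sum_{i}[u_i]_K\prod_{j\ne i}\max_{K'\le K}[u_j]_{K'} .
\]
The same holds in $H^s_G$, $s>\frac Q2$, without parity, with sums in place of maxima.
\item Let $W=\U\psi$, where $\psi$ is bounded and vanishes on $(0,1)$. Assume that $|\psi|\lesssim g_N$ on $I_N$, with $(g_N)$ nondecreasing. Then, for $v\in\B$,
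\[
 [F(W+v)-F(W)]_N\lesssim\sum_K\omega_{N,K}\big(g_K^{\kappa-1}+\|v\|_\B^{\kappa-1}\big)\{v\}_K .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
With $S_{1/2}=0$, telescoping gives the identity in $L^2$
\[
 u_1\cdots u_\kappa=\sum_K\sum_iw_{K,i},\qquad w_{K,i}=P_Ku_i\prod_{j<i}S_Ku_j\prod_{j>i}S_{K/2}u_j .
\]
Let $m=[u_i]_K\prod_{j\ne i}\max_{K'\le K}[u_j]_{K'}$. The Leibniz rule, Lemma~\ref{lem.bern} and \eqref{low} give
\begin{equation}\label{piece}
 \|X^kw_{K,i}\|_{L^2}\lesssim K^{k-Q/2}m .
\end{equation}
For $N\le K$, take $k=0$ to get $[w_{K,i}]_N\lesssim(N/K)^{Q/2}m$. For $N>K$, use $\|P_Nw\|_{L^2}\le N^{-2l}\|\Delta_G^lw\|_{L^2}$ to get $[w_{K,i}]_N\lesssim(K/N)^{2l-Q/2}m$ for every $l$. This proves (i). Without parity, the first bound in \eqref{low} holds with a sum in place of the maximum.

For (ii), expand the difference into products that contain at least one factor $v$ or $\bar v$, and decompose each product as above. We claim that \eqref{piece} holds with $m=(g_K+\|v\|_\B)^{\kappa-1}\{v\}_K$. If $P_K$ falls on $v$ or $\bar v$, this follows from $[v]_K\le\{v\}_K$. Otherwise it falls on $W$ or $\overline W$. We then apply the second bound of \eqref{low} to one factor $v$ or $\bar v$, and absorb the weight $\langle Kx\rangle$ by \eqref{U.weight}.
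\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.lwp}]
The group $e^{it\Delta_G}$ preserves parity and each $[u]_N$. Since $\kappa$ is odd, $F$ preserves oddness. Lemma~\ref{lem.prod}(i) and Schur's test give
\begin{gather*}
 \|F(u)-F(w)\|_\B\lesssim(\|u\|_\B+\|w\|_\B)^{\kappa-1}\|u-w\|_\B,\\
 \|F(u)\|_{H^s_G}\lesssim_s\|u\|_\B^{\kappa-1}\|u\|_{H^s_G}\qquad (s\ge Q/2).
\end{gather*}
Hence the Duhamel map is a contraction on a ball of $\mathcal C^0L^2\cap L^\infty\B$, on a time interval of length $c\|u_0\|_\B^{1-\kappa}$. The iterates stay bounded in $H^s_G$ if $u_0\in H^s_G$. This gives existence, Lipschitz dependence, the blow-up criterion and the persistence of regularity. By interpolation, $u$ and $F(u)$ belong to $\mathcal C^0H^1_G$, which justifies the usual proof of the conservation laws. Uniqueness of bounded solutions follows from Gr\"onwall's lemma in $L^2$.
\end{proof}

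Lemma~\ref{lem.prod}(i) also shows that $\kappa$-fold products are bounded on $H^s_G$ for $s>\frac Q2$, which is the classical theory.

\section{Finite time blow-up}\label{sec.blowup}

We first reduce Theorem~\ref{thm.A} to three statements, which are proved in the subsections below. Replacing $u(t,x,y)$ by $u(t,x,y+Qt)$ turns \eqref{NLS} into
\begin{equation}\label{moving}
 i\partial_tu=Lu+F(u),\qquad L=-\Delta_G+iQ\partial_y .
\end{equation}
On level $m$, the operator $L$ is multiplication by $(2m+d)|\eta|-Q\eta$. Let $\Pi$ be the orthogonal projector on the part $\eta>0$ of level $1$. Odd functions involve only odd levels, so
\begin{equation}\label{gap}
 L\Pi=0,\qquad L\ge\tfrac4{d+6}(-\Delta_G)\quad\text{on odd functions in }\ker\Pi .
\end{equation}
We therefore start from the resonant equation $i\partial_tW=\Pi F(W)$.

\begin{lemma}[The resonant equation]\label{lem.res}
There is a finite positive measure $\nu$ on $(0,\infty)^\kappa$ such that, for every bounded $\psi$ vanishing on $(0,1)$,
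\[
 \Pi F(\U\psi)=\U\N(\psi),\qquad \N(\psi)(\eta):=\int\prod_{j=1}^\kappa\psi(\tau_j\eta)^{(j)}\dd\nu(\tau).
\]
If $0\le z_j<\frac12$ and $\sum z_j\le1$, then
\begin{equation}\label{moments}
 \int\prod_j\max(\tau_j,\tau_j^{-1})^{z_j}\dd\nu<\infty .
\end{equation}
\end{lemma}

\begin{proposition}[Self-similar solutions]\label{prop.profile}
Fix $\mu>0$ large enough. There exist $\alpha>0$, $\theta\in\mathbb C$ with $\Re\theta=r$, and $\eps_0\in(0,\frac1{16}]$ with the following property. For $|\eps|\le\eps_0$ there is a smooth function $\phi_\eps$ on $\R$, with bounded derivatives, such that
\begin{equation}\label{phi.bounds}
 |\phi_\eps(\xi)|\lesssim(1+e^{-\xi})^{-r},\qquad|\phi_\eps(\xi)-1|\lesssim e^{-r\xi/2},
\end{equation}
and such that, for all $T,\Lambda>0$, the function
\[
 \psi_{\eps,\Lambda}(t,\eta)=\alpha\,(T-t)^{-\theta}\,\eta^{i\mu}\,\phi_\eps\Big(\log\frac{(T-t)\eta^\eps}\Lambda\Big)
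\]
solves $i\partial_t\psi=\N(\psi)$ for $t<T$.
\end{proposition}

The function $g(t,\eta)=(T-t+\Lambda\eta^{-\eps})^{-r}$ satisfies $g(t,\tau\eta)\le\max(\tau,\tau^{-1})^{|\eps|r}g(t,\eta)$. Hence \eqref{phi.bounds}, the equation and \eqref{moments} give
\begin{equation}\label{psi.bounds}
 |\psi_{\eps,\Lambda}|\lesssim g,\qquad|\partial_t\psi_{\eps,\Lambda}|\lesssim g^\kappa .
\end{equation}
For $0<\eps\le\eps_0$ and $\Lambda\ge\max(1,T)$, we set
\[
 g_N(t)=g(t,N^2)=(T-t+\Lambda N^{-2\eps})^{-r}.
\]
This quantity is nondecreasing in $N$ and $t$. Since $r\kappa\in(1,\frac32]$, it satisfies
\begin{equation}\label{g.bounds}
 g_K^{\kappa-1}\le\omega_{N,K}^{-1/8}\,g_N^{\kappa-1},\qquad g_N^\kappa\le\Lambda^{-1}N .
\end{equation}

\begin{proposition}[Estimate of the remainder]\label{prop.rem}
Let $t_0<T$. Let $\psi\in\mathcal C^1([0,t_0],L^\infty)$ vanish for $\eta<1$, with $|\psi|\lesssim g_N$ and $|\partial_t\psi|\lesssim g_N^\kappa$ on $I_N$. Set $W=\U\psi$ and $E=i\partial_tW-\Pi F(W)$. Then $[E]_N\lesssim g_N^\kappa$. If $u=W+v$ solves \eqref{moving} in $\B$ on $[0,t_0]$, then
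\begin{multline}\label{rem}
 [v(t)]_N\le[v(0)]_N+\frac{C(1+T)}{\Lambda N}+\int_0^t[E]_N\dd t'\\
 +C\int_0^t\sum_K\omega_{N,K}\big(g_K^{\kappa-1}+\|v\|_\B^{\kappa-1}\big)\{v\}_K\dd t' .
\end{multline}
\end{proposition}

Note that $\|v(t)\|_\B=\|e^{itL}u(t)-W(t)\|_\B$ is continuous in $t$, by Duhamel's formula. From now on, $\chi$ is a smooth nondecreasing function equal to $0$ on $(0,1]$ and to $1$ on $[2,\infty)$.

\begin{proof}[Proof of Theorem~\ref{thm.A}]
We take $\psi=\chi\psi_{\eps,\Lambda}$, $W=\U\psi$ and $u_0=W(0)$. The parameter $\eps>0$ is chosen below in terms of $\gamma$, and then $\Lambda$ is taken large. Since $\psi(0,\cdot)$ is a symbol of order zero, integration by parts in $\eta$ shows that $u_0$ is smooth away from the origin and rapidly decreasing at infinity, with all its derivatives. By \eqref{U.weight} and \eqref{psi.bounds},
\[
 [u_0]_N\lesssim\min(T^{-r},\Lambda^{-r}N^{2\eps r}).
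\]
Letting $\Lambda\to\infty$ gives (iii).

\emph{Step 1: the source terms.} For $\eta\ge2$ we have
\[
 i\partial_t\psi-\N(\psi)=\int\Big(1-\prod_j\chi(\tau_j\eta)\Big)\prod_j\psi_{\eps,\Lambda}(t,\tau_j\eta)^{(j)}\dd\nu .
\]
The bracket is at most $\sum_j(2/\tau_j\eta)^{1/4}$, and the $j$-th factor is $O(\Lambda^{-r}(\tau_j\eta)^{\eps r})$. Since $\eps r\kappa\le\frac18$, \eqref{moments} shows that the integral is $O(\Lambda^{-1}\eta^{-1/8})$. By Lemma~\ref{lem.res} and \eqref{U.weight},
\[
 [E]_N\lesssim\Lambda^{-1}N^{-1/4}
\]
whenever $I_N\subset[2,\infty)$. For the finitely many other $N$, the same bound follows from $[E]_N\lesssim g_N^\kappa$. So, for the solution with datum $u_0+v_0$, the first three terms in \eqref{rem} add up to at most
\[
 \delta_1N^{-\gamma},\qquad\delta_1:=\|v_0\|_{\B^\gamma}+C(1+T)\Lambda^{-1}.
\]

\emph{Step 2: a weighted Gr\"onwall argument.} Assume that $\|v\|_\B\le1$ on $[0,t_0]$, with $t_0<\min(T,T^*)$. For $A\ge1$ and $M\in2^{\mathbb N}$, let
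\[
 b_N(t)=\min(N,M)^{-\gamma}\exp\Big(A\int_0^t(1+g_N^{\kappa-1})\dd t'\Big),\qquad z=\sup_{t\le t_0}\sup_N\frac{[v(t)]_N}{b_N(t)} .
\]
Then $z\le M^\gamma<\infty$. The integral
\begin{equation}\label{intg}
 \int_0^tg_N^{\kappa-1}\dd t'=\log\frac{T+\Lambda N^{-2\eps}}{T-t+\Lambda N^{-2\eps}}
\end{equation}
is a $2\eps$-Lipschitz function of $\log N$. If $2A\eps\le\gamma/2$, it follows that $b_K\le\omega_{N,K}^{-3/8}b_N$, and therefore $\{v\}_K\lesssim zb_K$. With \eqref{g.bounds} and $\sum_K\omega_{N,K}^{1/2}\lesssim1$, the last term in \eqref{rem} is at most
\[
 C_1z\int_0^t(1+g_N^{\kappa-1})\,b_N\dd t'\le\frac{C_1}A\,z\,b_N(t).
\]
Here $C_1\ge1$ does not depend on $A,\eps,\gamma,M,T$ or $\Lambda$. We choose $A=2C_1$, and then $\eps\le\eps_0$ with $2A\eps\le\gamma/2$. Thus $z\le\delta_1+z/2$, that is, $z\le2\delta_1$.

Since $\Lambda\ge T$, the right-hand side of \eqref{intg} is at most $\log(2N^{2\eps})$. Letting $M\to\infty$, we obtain
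\begin{equation}\label{v.bound}
 \|v(t)\|_{\B^{\gamma/2}}\le2^{A+1}e^{AT}\delta_1\qquad(0\le t\le t_0).
\end{equation}
For $\Lambda$ large and $\delta$ small, the right-hand side is at most $\frac12$. By continuity, \eqref{v.bound} then holds for all $t<\min(T,T^*)$. Since $\|W(t)\|_\B\lesssim(T-t)^{-r}$, the blow-up criterion gives $T^*\ge T$.

\emph{Step 3: conclusion.} By \eqref{U.point}, \eqref{phi.bounds} and dominated convergence,
\[
 \lim_{x_1\to0}|W(t,x_1e_1,0)|=\sqrt2\,\alpha\,\big|\Gamma(\tfrac12+i\mu)\big|\,(T-t)^{-r}.
\]
By Corollary~\ref{cor.embed}, $v(t)$ is continuous and vanishes at the origin. Hence
\begin{equation}\label{lower}
 \|u(t)\|_{L^\infty}\ge\sqrt2\,\alpha\,\big|\Gamma(\tfrac12+i\mu)\big|\,(T-t)^{-r},
\end{equation}
and $T^*=T$. Set $\ell(t)=((T-t)/\Lambda)^{1/(2\eps)}$ and $\Phi=\U(\alpha\eta^{i\mu}\phi_\eps(\eps\log\eta))$. By \eqref{U.basic},
\[
 \U\psi_{\eps,\Lambda}(t)=(T-t)^{-\theta}\ell(t)^{-2i\mu}\,\Phi\big(x/\ell(t),y/\ell(t)^2\big).
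\]
Both $v$ and $\U((1-\chi)\psi_{\eps,\Lambda})$ are bounded uniformly in $t$. Returning to the original frame gives \eqref{selfsim} and the upper bound in (i).

For (ii) we may assume $\gamma'\le\frac14$. On $[0,t_0]$ with $t_0<\min(T,T^*)$, the quantities $g_K$ and $\|v\|_\B$ are bounded, uniformly in $K$. Multiply \eqref{rem} by $\min(N,M)^{\gamma'}$, take the supremum over $N$, apply Gr\"onwall's lemma and let $M\to\infty$. This shows that $v(t)\in\B^{\gamma'}$. So \eqref{lower} holds for all $t<\min(T,T^*)$, which forces $T^*\le T$.
\end{proof}

We can now check Remark~\ref{rem.explicit}. We have $\U(\eta^{i\mu})=\Gamma(\frac12+i\mu)\,x_1(\frac{|x|^2}2-iy)^{-1/2-i\mu}$, and $\zeta\,\U(\eta^{i\mu})-\U(\chi\eta^{i\mu})$ is an odd Schwartz function. By \eqref{phi.bounds} and \eqref{U.weight}, $u_0-\alpha T^{-\theta}\U(\chi\eta^{i\mu})\in\B^{\eps r}$. Choose $T$ such that $\alpha T^{-r}|\Gamma(\frac12+i\mu)|=|a|$. Up to a constant phase, the datum of the remark then belongs to $u_0+\B^{\eps r}$, and (ii) applies.

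\subsection{The resonant equation and its homogeneous solutions}

\begin{proof}[Proof of Lemma~\ref{lem.res}]
Assume first that $\psi$ has compact support. Then $F(\U\psi)=\int_\R e^{i\eta y}k(x,\eta)\dd\eta$, where
\[
 k(x,\eta)=\int x_1^\kappa\,e^{-(\eta_1+\dots+\eta_\kappa)|x|^2/2}\prod_j\frac{\psi(\eta_j)^{(j)}}{\sqrt{\eta_j}}\dd\eta_2\cdots\dd\eta_\kappa .
\]
The integral is over $\eta_j>0$ with $\sum_{j\le p}\eta_j-\sum_{j>p}\eta_j=\eta$. For $\eta>0$, the function $k(\cdot,\eta)$ is orthogonal to $x_je^{-\eta|x|^2/2}$ for $j\ge2$, by parity. Its component along $x_1e^{-\eta|x|^2/2}$ is obtained by replacing the $x$-dependent factor with
\[
 \frac{\int x_1^{2p}e^{-(\eta_1+\dots+\eta_p)|x|^2}\dd x}{\int x_1^2e^{-\eta|x|^2}\dd x}=c_{d,p}\,\eta^{Q/2}(\eta_1+\dots+\eta_p)^{-p-d/2},\qquad c_{d,p}>0 .
\]
After the substitution $\eta_j=\tau_j\eta$, this component equals $\eta^{-1/2}\N(\psi)(\eta)$, where
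\[
 \dd\nu=c_{d,p}\,S^{-p-d/2}\prod_j\tau_j^{-1/2}\dd\tau_2\cdots\dd\tau_\kappa,\qquad S=\sum_{j\le p}\tau_j=1+\sum_{j>p}\tau_j .
\]

We now compute the moments of $\nu$. Let $z_j\in\mathbb C$, $Z=\sum_jz_j$, $Z_+=\sum_{j\le p}z_j$ and $Z_-=Z-Z_+$. Assume that $\Re z_j>-\frac12$ and $\Re Z<\frac{Q+1}2$. For fixed $S$, the integrals over the two groups of variables are Dirichlet integrals, so
\[
 \int\prod_j\tau_j^{z_j}\dd\nu=\frac{c_{d,p}\prod_j\Gamma(\frac12+z_j)}{\Gamma(\frac p2+Z_+)\Gamma(\frac{p-1}2+Z_-)}\int_1^\infty S^{Z_+-\frac{Q+p}2}(S-1)^{\frac{p-3}2+Z_-}\dd S .
\]
The last integral is a Beta function, and we obtain
\begin{equation}\label{gamma}
 \int\prod_j\tau_j^{z_j}\dd\nu=c_{d,p}\,\frac{\Gamma(\frac{Q+1}2-Z)\prod_j\Gamma(\frac12+z_j)}{\Gamma(\frac p2+Z_+)\,\Gamma(\frac{Q+p}2-Z_+)},
\end{equation}
with absolute convergence. This proves \eqref{moments}.

For general $\psi$, apply the identity to $\psi\mathbf 1_{\eta\le R}$ and let $R\to\infty$. The left-hand side converges in $L^2$, by \eqref{U.basic} and \eqref{U.weight}. The right-hand side converges pointwise, by dominated convergence.
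\end{proof}

Since $\N$ commutes with dilations, $\N(\eta^{i\mu})=\lambda(\mu)\eta^{i\mu}$ for $\mu\in\R$, where $\lambda(\mu)=\int\prod_j(\tau_j^{i\mu})^{(j)}\dd\nu$. The blow-up comes from the fact that this number is not real. This does not contradict the conservation of mass, because $\U(\eta^{i\mu})$ has infinite mass.

\begin{lemma}\label{lem.lambda}
For $\mu>0$ large enough, $\Im\lambda(\mu)>0$.
\end{lemma}

\begin{proof}
By \eqref{gamma},
\[
 \lambda(\mu)=c_{d,p}\,\big|\Gamma(\tfrac12+i\mu)\big|^{2p-2}\,\frac{\Gamma(\frac12+i\mu)\,\Gamma(\frac{Q+1}2-i\mu)}{\Gamma(\frac p2+ip\mu)\,\Gamma(\frac{Q+p}2-ip\mu)}\ne0 .
\]
For real $b,b'$ and $\mu\to+\infty$, Stirling's formula gives, modulo $2\pi$,
\[
 \arg\big(\Gamma(b+i\mu)\Gamma(b'-i\mu)\big)=\frac\pi2(b-b')+\frac{(b'-b)(b+b'-1)}{2\mu}+O(\mu^{-2}).
\]
We have $b'-b=\frac Q2$ both in the numerator and in the denominator. Therefore
\[
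 \arg\lambda(\mu)=\frac Q{4\mu}\Big(\frac Q2-\frac{Q/2+p-1}p\Big)+O(\mu^{-2})=\frac{dQ(p-1)}{8p\mu}+O(\mu^{-2}).\qedhere
\]
\end{proof}

We fix such a $\mu$, write $\lambda=\lambda(\mu)$, and set
\[
 \alpha=(r/\Im\lambda)^r,\qquad\theta=-i\lambda\alpha^{\kappa-1}.
\]
Then $\Re\theta=r$, and $\alpha(T-t)^{-\theta}\eta^{i\mu}$ is an exact solution of $i\partial_t\psi=\N(\psi)$.

\subsection{Construction of the profiles}
The homogeneous solution blows up at all frequencies at once. The profile $\phi_\eps$ connects it to zero at low frequencies if $\eps>0$, and at high frequencies if $\eps<0$.

\begin{proof}[Proof of Proposition~\ref{prop.profile}]
The complex measure $\dd\rho=\lambda^{-1}\prod_j(\tau_j^{i\mu})^{(j)}\dd\nu$ has total mass $1$. Define
\[
 \M_\eps(\phi)(\xi)=\int\prod_j\phi(\xi+\eps\log\tau_j)^{(j)}\dd\rho(\tau).
\]
Since $i\theta=\lambda\alpha^{\kappa-1}$, the function $\psi_{\eps,\Lambda}$ solves $i\partial_t\psi=\N(\psi)$ as soon as $\phi=\phi_\eps$ satisfies
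\begin{equation}\label{profile}
 \phi'=\theta\big(\phi-\M_\eps(\phi)\big).
\end{equation}
For $\eps=0$ we have $\M_0(\phi)=F(\phi)$, and $\phi_0(\xi)=(1+e^{-\xi})^{-\theta}$ is a solution.

Let $Y$ be the space of continuous functions with $\|f\|_Y=\sup e^{r|\xi|/2}|f(\xi)|<\infty$, and let $Y^1=\{h\in Y: h'\in Y\}$. Note that $\phi_0'\in Y$. With $\phi=\phi_0+h$, equation \eqref{profile} reads
\begin{equation}\label{fixed}
 \mathcal Lh=R(h)+\theta(\M_0-\M_\eps)(\phi_0+h).
\end{equation}
Here $\mathcal L$ is the linearization at $\phi_0$ of $\phi\mapsto\phi'-\theta\phi+\theta F(\phi)$. The map $R:Y^1\to Y$ is a polynomial in $(h,\bar h)$ with bounded coefficients, vanishing to second order at $0$.

We claim that $\mathcal L$ has a bounded right inverse $Y\to Y^1$. A computation gives
\[
 \mathcal L(\phi_0k)=\phi_0\Big(k'+\frac\theta r\,\frac{e^\xi}{1+e^\xi}\,\Re k\Big).
\]
Given $f\in Y$, the function $q=f/\phi_0$ is $O(e^{-r\xi/2}\|f\|_Y)$ on all of $\R$. Since $\Re\theta=r$, we solve $\mathcal L(\phi_0k)=f$ by setting
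\begin{align*}
 \Re k(\xi)&=\frac1{1+e^\xi}\int_0^\xi(1+e^{\xi'})\Re q(\xi')\dd\xi',\\
 \Im k(\xi)&=-\int_\xi^\infty\Big(\Im q(\xi')-\frac{\Im\theta}r\frac{e^{\xi'}}{1+e^{\xi'}}\Re k(\xi')\Big)\dd\xi' .
\end{align*}
Both $k$ and $k'$ are $O(e^{-r\xi/2}\|f\|_Y)$. Hence $\|\phi_0k\|_{Y^1}\lesssim\|f\|_Y$, as claimed.

Next,
\[
 (\M_\eps-\M_0)(\phi)(\xi)=\sum_l\int_0^\eps\!\!\int\log\tau_l\;\phi'(\xi+\sigma\log\tau_l)^{(l)}\prod_{j\ne l}\phi(\xi+\sigma\log\tau_j)^{(j)}\dd\rho\dd\sigma .
\]
Translation by $\sigma\log\tau$ has norm at most $\max(\tau,\tau^{-1})^{|\sigma|r/2}$ on $Y$. By \eqref{moments}, the last term in \eqref{fixed} therefore maps the unit ball of $Y^1$ into $Y$, with size and Lipschitz constant $O(|\eps|)$. For small $|\eps|$, the contraction principle gives a solution of \eqref{fixed} with $\|h\|_{Y^1}\lesssim|\eps|$.

The function $\phi_\eps=\phi_0+h$ is bounded and satisfies the second bound in \eqref{phi.bounds}. Differentiating \eqref{profile} shows that all its derivatives are bounded. It remains to improve its decay at $-\infty$. We know that $|\phi_\eps|\lesssim e^{r\xi/2}$, so $|\M_\eps(\phi_\eps)|\lesssim e^{\kappa r\xi/2}$ by \eqref{moments}. Since $\kappa>2$, the function
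\[
 (e^{-\theta\xi}\phi_\eps)'=-\theta e^{-\theta\xi}\M_\eps(\phi_\eps)
\]
is integrable on $(-\infty,0)$, uniformly in $\eps$. Hence $|\phi_\eps|\lesssim e^{r\xi}$ for $\xi\le0$.
\end{proof}

\subsection{Estimate of the remainder}

\begin{proof}[Proof of Proposition~\ref{prop.rem}]
By \eqref{U.weight}, $[W]_N\lesssim g_N$ and $[\partial_tW]_N\lesssim g_N^\kappa$. Lemma~\ref{lem.prod}(i) and \eqref{g.bounds} then give
\begin{equation}\label{FW}
 [F(W)]_N\lesssim g_N^\kappa,\qquad[\partial_tF(W)]_N\lesssim g_N^{2\kappa-1}.
\end{equation}
In particular $[E]_N\lesssim g_N^\kappa$. Since $LW=0$, the remainder solves
\[
 i\partial_tv=Lv+\big(F(W+v)-F(W)\big)-E+(1-\Pi)F(W).
\]
We apply $P_N$ to Duhamel's formula. The datum, $E$ and Lemma~\ref{lem.prod}(ii) account for all the terms of \eqref{rem} except the second one.

It remains to treat $f=(1-\Pi)F(W)$, which is odd. For $N=1$, its contribution is $O(Tg_1^\kappa)=O(T/\Lambda)$. For $N\ge2$, \eqref{gap} shows that $L\gtrsim N^2$ on the odd part of the range of $(1-\Pi)P_N$. Integrating by parts in time and using \eqref{FW}, we get
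\[
 \Big[\int_0^te^{-i(t-t')L}f(t')\dd t'\Big]_N\lesssim N^{-2}\Big(g_N(t)^\kappa+\int_0^tg_N^{2\kappa-1}\dd t'\Big)\lesssim N^{-2}g_N(t)^\kappa,
\]
because $\partial_t(g_N^\kappa)=r\kappa\,g_N^{2\kappa-1}$. By \eqref{g.bounds}, this is $O(\Lambda^{-1}N^{-1})$.
\end{proof}

\section{Applications to the classical Cauchy theory}\label{sec.classical}

To obtain smooth data, we glue a profile with $\eps>0$ to a profile with $\eps<0$. The solution follows the homogeneous one on a shrinking band of frequencies. The next lemma controls it long enough for the amplitude to grow by a power of the largest frequency in the datum. In this section $\eps=\eps_0$ and $T=1$.

\begin{lemma}\label{lem.gain}
There exists $c_0\in(0,\frac12)$ such that, for all large $\Lambda$, there is an odd Schwartz function $u_0$ with
\[
 \|u_0\|_\B\lesssim1,\qquad\|u_0\|_{L^2}\lesssim\Lambda^{-r},\qquad\|u_0\|_{H_G^{Q/2+\gamma}}\lesssim_\gamma\Lambda^{2\gamma/\eps}\quad(\gamma>0),
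\]
whose solution exists up to $t_\Lambda=1-\Lambda^{-c_0}$ and satisfies $\|u(t_\Lambda)\|_{L^\infty}\gtrsim\Lambda^{rc_0}$.
\end{lemma}

\begin{proof}
Let $\eta_*=\Lambda^{2/\eps}$, $\psi_+=\psi_{\eps,\Lambda}$ and $\psi_-=\psi_{-\eps,\Lambda^{-3}}$. Set
\[
 \psi=\chi_+\psi_++\chi_-\psi_-,\qquad\chi_+=\chi(\eta)-\chi(\eta/\eta_*),\qquad\chi_-=\chi(\eta/\eta_*)-\chi(\eta/\eta_*^2).
\]
We work on $0\le t\le1-\Lambda^{-1}$. On the support of $\chi_-$ we have $\Lambda\eta^{-\eps}\le1-t$. Hence, by \eqref{psi.bounds}, $\psi$ satisfies the assumptions of Proposition~\ref{prop.rem}.

Let $W=\U\psi$ and $u_0=W(0)$. Since $\psi(0,\cdot)\in\mathcal C_c^\infty(0,\infty)$, the datum is a Schwartz function. It satisfies $[u_0]_N\lesssim\min(1,\Lambda^{-r}N^{2\eps r})$, and $[u_0]_N=0$ for $N>C\eta_*$. The three bounds on $u_0$ follow.

We now estimate $E$. Write $\eta^\eps=\Lambda^h$ and $e=\Lambda^{-r/4}(1-t)^{-1}$. The cutoffs vary only near $h=0$, $2$ and $4$. By \eqref{phi.bounds}, we have $|\psi_\pm|\lesssim(1-t)^{-r}$ everywhere, and
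\begin{gather*}
 \psi_+=O(e)\ \text{ if }h\le\tfrac12,\qquad\psi_-=O(e)\ \text{ if }h\ge\tfrac72,\\
 \psi_\pm=\alpha(1-t)^{-\theta}\eta^{i\mu}+O(e)\ \text{ if }\tfrac32\le h\le\tfrac52 .
\end{gather*}
Consequently $\psi-\psi_+=O(e)$ for $h\le\frac52$, and $\psi-\psi_-=O(e)$ for $h\ge\frac32$. Also $\psi=O(e)$ for $h\notin(\frac12,\frac72)$. Now
\[
 i\partial_t\psi-\N(\psi)=\sum_\pm\chi_\pm\big(\N(\psi_\pm)-\N(\psi)\big)-(1-\chi_+-\chi_-)\N(\psi).
\]
By \eqref{moments} with exponent $\frac14$, there is a set of $\nu$-measure $O(\Lambda^{-1/(16\eps)})=O(\Lambda^{-1})$ outside which each dilation $\eta\mapsto\tau_j\eta$ changes $h$ by at most $\frac14$. So each term above is $O(e(1-t)^{-1})$. Using \eqref{U.weight} for $N\ge2$, and $[E]_1\lesssim g_1^\kappa\le\Lambda^{-1}$, we obtain
\[
 \|E(t)\|_\B\lesssim\Lambda^{-r/4}(1-t)^{-2}.
\]

Let $u=W+v$ be the solution of \eqref{moving} with datum $u_0$. As long as $\|v\|_\B\le1$, \eqref{rem} and $g_K^{\kappa-1}\le(1-t)^{-1}$ give
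\[
 \|v(t)\|_\B\le\frac{C\Lambda^{-r/4}}{1-t}+C_2\int_0^t\frac{\|v(t')\|_\B}{1-t'}\dd t' .
\]
By Gr\"onwall's lemma, $\|v(t)\|_\B\le C\Lambda^{-r/4}(1-t)^{-1-C_2}$. Choose $c_0$ with $c_0(1+C_2)<r/4$. For large $\Lambda$, a continuity argument shows that $u$ exists on $[0,t_\Lambda]$, with $\|v\|_\B\le1$.

Finally, \eqref{U.point}, \eqref{phi.bounds} and dominated convergence give
\[
 \Lambda^{-rc_0}\big|W(t_\Lambda,\eta_*^{-1/2}e_1,0)\big|\longrightarrow\sqrt2\,\alpha\,\big|\Gamma(\tfrac12+i\mu)\big|\qquad(\Lambda\to\infty).
\]
Since $\|v\|_{L^\infty}\lesssim1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B}]
Let $c=r^2\eps\min(\frac1{2Q},\frac{c_0}{16})$, $0<\gamma\le c$ and $s=\frac Q2+\gamma$.

(i) By Proposition~\ref{prop.lwp}, the solution of Lemma~\ref{lem.gain} belongs to every $H^k_G$ on $[0,t_\Lambda]$. Apply the scaling \eqref{scaling} with $\ell=\Lambda^{-2\gamma/(r\eps)}$. As $\Lambda\to\infty$,
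\[
 \|u^\ell(0)\|_{L^2}\lesssim\ell^{-Q/2}\Lambda^{-r}\le\Lambda^{-r/2}\to0,\qquad\|(-\Delta_G)^{s/2}u^\ell(0)\|_{L^2}\lesssim_\gamma\ell^{2r}\Lambda^{2\gamma/\eps}=\Lambda^{-2\gamma/\eps}\to0 .
\]
The time $t=t_\Lambda\ell^{-2}$ tends to infinity, and
\[
 \|u^\ell(t)\|_{L^\infty}\gtrsim\Lambda^{rc_0-4\gamma/\eps}\ge\Lambda^{3rc_0/4},\qquad t^{c/\gamma}\le\Lambda^{4c/(r\eps)}\le\Lambda^{rc_0/4}.
\]
This proves (i).

(ii) Let $\mathcal O\subset H^s_G$ be the interior of the set of data whose classical solution blows up in finite time. Let $\mathcal O_n$ be the set of data whose solution satisfies $\|u(t)\|_{L^\infty}>n\langle t\rangle^{c/\gamma}$ at some time $t\ge0$ of its existence interval. It is open, by continuous dependence. Every element of $\bigcap_n(\mathcal O\cup\mathcal O_n)$ satisfies the alternative in (ii). By Baire's theorem, it suffices to show that each $\mathcal O\cup\mathcal O_n$ is dense. The complement of $\mathcal O$ is the closure of the set of data with global solutions. So it is enough to approximate the datum of a global solution $u$ by elements of $\mathcal O_n$.

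By (i), there is a solution $w$ on some interval $[0,t_1]$, with $\|w(0)\|_{H^s_G}$ as small as we wish and $\|w(t_1)\|_{L^\infty}>n\langle t_1\rangle^{c/\gamma}$. Let $w_R$ be its translate by $R$ in the variable $y$. Then
\[
 F(u+w_R)-F(u)-F(w_R)\longrightarrow0\quad\text{in }L^\infty([0,t_1],H^s_G)\text{ as }R\to\infty .
\]
Indeed, this expression vanishes for large $R$ if $u$ and $w$ are replaced by compactly supported functions. The general case follows from the product estimate in $H^s_G$, the density of $\mathcal C_c^\infty$, and the compactness of the two trajectories.

By Gr\"onwall's lemma, the solution with datum $u(0)+w_R(0)$ exists on $[0,t_1]$ for large $R$, and it differs from $u+w_R$ by $o(1)$ in $H^s_G$. Since $u(t_1)$ vanishes at infinity,
\[
 \liminf_{R\to\infty}\|u(t_1)+w_R(t_1)\|_{L^\infty}\ge\|w(t_1)\|_{L^\infty}.
\]
Hence $u(0)+w_R(0)\in\mathcal O_n$ for large $R$, which completes the proof.
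\end{proof}

\end{document}
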